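\documentclass{article}
\usepackage{amsthm,amsmath,amssymb}

\title{Fast growth of the number of periodic points in real-analytic\\ and in typical smooth non-conservative dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\RR{\mathbb{R}}
\def\CC{\mathbb{C}}
\def\ZZ{\mathbb{Z}}
\def\cU{\mathcal{U}}
\def\cS{\mathcal{S}}
\def\cE{\mathcal{E}}
\def\one{\mathbf{1}}
\def\sL{\mathsf{L}}
\def\sR{\mathsf{R}}
\def\fm{\mathfrak{m}}
\def\eps{\varepsilon}
\def\del{\partial}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Img}{Im}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\id}{id}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\begin{document}
\maketitle

\begin{abstract}
On every closed manifold of dimension at least three we construct an open set of diffeomorphisms with two properties. Real-analytic maps whose number of periodic points grows faster than a prescribed sequence are dense in it. In a generic $C^\infty$ finite-parameter family of maps in it, such growth occurs at every parameter. No invariant volume or symplectic form is assumed. The second result gives a negative answer, in the $C^\infty$ category, to Arnold's problem on typical exponential growth.
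\end{abstract}

\section{Introduction}

This article concerns the number of periodic points of a diffeomorphism which is either very regular or typical. Following \cite{As}, we say that $f$ satisfies (Exp) if the number of fixed points of $f^n$ is at most exponential in $n$. Artin and Mazur \cite{AM} found an exponential bound, for isolated periodic points, on a dense set of smooth maps. In dimension one, Martens, de Melo and van Strien \cite{MMS} obtained such a bound in the absence of flat critical points. In higher dimensions, arbitrarily fast growth is locally generic, by Kaloshin \cite{Ka}, Bonatti, D\'iaz and Fisher \cite{BDF}, Asaoka, Shinohara and Turaev \cite{AST}, and Berger \cite{Be}.

These genericity results use perturbations which are not real-analytic. Asaoka \cite{As} proved that fast growth is dense in an open set of real-analytic \emph{Hamiltonian} diffeomorphisms of the two-torus. His proof rests on KAM circles, which persist because the area is preserved. The problem without that hypothesis is raised in \cite{AST} and \cite{Be}. Our first main result solves it in dimension at least three. We write $\Per_h(f,n)$ for the set of hyperbolic periodic points of least period $n$. The $C^\omega$ topology is the direct limit topology used in \cite{As} (see Section \ref{ss:top}).

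\begin{thm}\label{thm:analytic}
Let $M$ be a closed real-analytic manifold with $\dim M\ge3$. There is a non-empty open subset $\cU_*$ of $\Diff^\omega(M)$ such that, for any sequence $(\gamma_n)_{n\ge1}$ of positive integers, the maps $f$ with the following properties are dense in $\cU_*$:
\begin{enumerate}
\item Every periodic point of $f$ is hyperbolic.
\item $\displaystyle\limsup_{n\to\infty}\frac{\#\Per_h(f,n)}{\gamma_n}=\infty$.
\end{enumerate}
\end{thm}

A property is \emph{$C^r$-typical} in the sense of Kolmogorov--Arnold if it holds at almost every parameter of a generic finite-parameter $C^r$ family. Arnold asked for a proof that (Exp) is typical for smooth maps \cite[Problems 1992-13, 1994-47]{Ar}. Asaoka \cite{As} disproved this within the class of $C^\infty$ area-preserving surface diffeomorphisms. For unrestricted diffeomorphisms in dimension at least three, Berger \cite{Be} disproved it for each \emph{finite} $r$, using an open set of families which depends on $r$ and on the number of parameters. He left the $C^\infty$ case open. He conjectured that there is an open set of diffeomorphisms in which every generic family, with any number of parameters, has fast growth at all small parameters. Recently Mints and Turaev \cite{MT} obtained parametric degeneracies of arbitrarily high order in Newhouse domains; the resulting phenomena occupy a ball of parameters which depends on the perturbation. Our second main result settles the $C^\infty$ case.

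\begin{thm}\label{thm:smooth}
Let $M$ be a closed $C^\infty$ manifold with $\dim M\ge3$. There is a non-empty open subset $\cU$ of $\Diff^4(M)$ with the following property. For any $4\le r\le\infty$, any finite-dimensional closed disk $\Delta$ and any sequence $(\gamma_n)_{n\ge1}$ of positive integers, a generic $C^r$ family $(f_\mu)_{\mu\in\Delta}$ in $\cU$ satisfies
\[
\limsup_{n\to\infty}\frac{\#\Per_h(f_\mu,n)}{\gamma_n}=\infty\qquad\text{for every }\mu\in\Delta .
\]
In particular, \textup{(Exp)} is not $C^\infty$-typical in $\Diff^\infty(M)$.
\end{thm}

This proves Berger's conjecture for $4\le r\le\infty$ and $\dim M\ge3$. It is compatible with the stretched exponential bound of Kaloshin and Hunt \cite{KH}, which concerns prevalence. Both theorems remove the conservation law from the corresponding theorems of \cite{As}, at the price of one more dimension. We do not treat non-conservative surface diffeomorphisms or real-analytic families.

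The passage from Diophantine to rational rotations, and the gradual shrinking of complex domains, come from \cite{As}. The use of a horseshoe of circles, and of parabolic circle maps as an intermediate step, comes from \cite{Be}. We also build on the blenders of Bonatti and D\'iaz \cite{BD} and on Berger's parablenders \cite{Be16}, which control parameter jets of a fixed finite order. There are two new ingredients. Proposition \ref{prop:jets} produces parablenders of \emph{every} order inside one open set: the error made at one order is reused, with the opposite sign, to cancel itself. Section \ref{ss:config} produces infinitely many invariant circles with a common complex width from the homoclinic orbit of a single Diophantine circle.

\section{Smooth case}

Theorem \ref{thm:smooth} is a consequence of the following proposition.

\begin{prop}\label{prop:dense}
There is a non-empty open subset $\cU$ of $\Diff^4(M)$ with the following property. Given a $C^\infty$ family $(f_\mu)_{\mu\in\Delta}$ in $\cU$, integers $r\ge4$ and $n_0$, and a sequence $(\gamma_n)$, there is an arbitrarily $C^r$-close $C^\infty$ family $(\hat f_\mu)$ such that each $\mu\in\Delta$ admits $n\ge n_0$ with $\#\Per_h(\hat f_\mu,n)\ge n\gamma_n$.
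\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:smooth} from Proposition \ref{prop:dense}]
For fixed $n_0$, the last condition is open, since hyperbolic points persist and $\Delta$ is compact. It is dense among $C^r$ families for $4\le r\le\infty$ by the proposition. Take the intersection over $n_0$.
\end{proof}

\subsection{A horseshoe of circles}\label{ss:model}

Put $d=\dim M$, $S^1=\RR/\ZZ$ and $Q=[-1,1]^{d-2}$. In a coordinate ball, analytic if $M$ is, introduce coordinates $(x,u,s)\in S^1\times[-3,3]\times3Q$ by
\[
\big((9+s_1)\cos2\pi x,\ (9+s_1)\sin2\pi x,\ u,\ s_2,\dots,s_{d-2}\big).
\]
Our symbols are the \emph{digits} $0,\dots,99$ and two letters $\sL,\sR$. Define orientation-reversing circle diffeomorphisms by
\[
\tan\pi k_0(x)=-2\tan\pi x,\qquad k_j(x)=k_0(x-j/100),\qquad k_\sL=k_\sR=k_0 .
\]
Then $1/2\le|k_i'|\le2$, and $|k_0'|>1.55$ on $[-0.1,0.1]$.

For the symbols $i$, choose distinct $u^i\in(-\frac12,\frac12)$ and distinct $s^i\in\frac12Q$. For large $\Lambda$ there is a diffeomorphism $f_*$ of $M$ with
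\[
f_*(x,u,s)=\big(k_i^{-1}(x),\,-\Lambda(u-u^i),\,s^i+s/\Lambda\big)
\]
on $H_i=\{|u-u^i|\le2/\Lambda,\ s\in2Q\}$. Indeed, a half-turn of the ball acts as $(-x,-u,s)$. We compose it with a compactly supported diffeomorphism of the $(u,s)$-cube and with isotopies of the circles.

For $f$ near $f_*$, we write the \emph{branch} $(x',u',s')=f|_{H_i}(x,u,s)$ as
\[
(x,u,s')=\Psi_i(x',u',s),\qquad |u'|\le\tfrac32,\quad s\in\tfrac32Q .
\]
Fix a small $\theta_0>0$ and then $\eps_0\ll\theta_0$. Take $\Lambda$ large, and let $\cU$ be a $C^4$ neighborhood of $f_*$ in which each $\Psi_i$ is $\eps_0$-close in $C^4$ to $(k_i(x'),u^i,s^i)$.

We use the theory of normal hyperbolicity \cite{HPS}. The initial points of the orbits which follow a given bi-infinite sequence of branches form a $C^3$ circle. It is a graph over $x$ of slope $O(\eps_0)$, and it depends continuously on the sequence and on the branches. For a word $W$, let $C_W$ be the circle of the periodic sequence generated by $W$, and let $G_W$ be the inverse of $f^{|W|}|_{C_W}$. The circle is normally hyperbolic, and $G_W$ preserves the orientation when $|W|$ is even. If the derivatives of $G_W^{\pm n}$ grow subexponentially, then $C_W$ is normally hyperbolic of every order, hence $C^\infty$ when $f$ is.

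The map $G_0$ is $C^3$-close to $k_0$. It has a repelling fixed point $p^-$ near $x=0$ and an attracting one $p^+$ near $x=1/2$. Let $z\in\RR$ be an increasing linearizing coordinate of $G_0^2$ at $p^-$. Let $v(z)$, $z\ne0$, be an increasing linearizing coordinate at $p^+$, expressed in terms of $z$. For $k_0$ we have $v=-1/z$. The linearizing coordinates depend continuously in $C^2$ on the map, and $v$ is determined by one fundamental domain on each side. Hence, for small $\eps_0$,
\begin{equation}\label{eq:convex}
v'>0,\quad zv<0,\quad zv''<0\ \text{ on }\RR\setminus\{0\},\qquad v(0^\pm)=\mp\infty,\quad v(\pm\infty)=0 .
\end{equation}

\subsection{Stable disks and markers}\label{ss:disks}

Let $\Delta\subset\RR^k$. After an approximation, we may assume that the family is defined on a larger disk $\Delta'$ and that the $\Psi_i$ are real-analytic in all variables, including $\mu$. Take $\eps>0$ so small that the bounds on $\Psi_i$ hold, with $2\eps_0$, on a complex $10\eps$-neighborhood of its domain. Let $E$ be the space of holomorphic maps $\xi=(X,Y)$ from the complex $\eps$-neighborhood of $Q$ to $\CC^2$ which are real at real points and have finite norm $\sup|\xi|+\sup|D\xi|$. Put $\one=(1,0)$, $\ell(\xi)=X(0)$, $E'=\ker\ell$, and
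\[
\cS=\{\xi\in E\mid |Y(0)|\le1,\ |D\xi|\le\sqrt{\eps_0},\ |D^2\xi|\le\sqrt{\eps_0}\}/\ZZ\one .
\]
We regard $\xi$ as the disk $(x,u)=\xi(s)$. Its preimage $\tilde\xi=h_i(\xi)$ under the $i$-th branch is given by $(\tilde\xi(s),s')=\Psi_i(\xi(s'),s)$. The equation for $s'$ is a contraction. Its solution lies well inside the domain of $\xi$, and $Ds'=O(\eps_0)$. Thus $h_i$ maps $\cS$ into itself. It is holomorphic in $(\xi,\mu)$, with uniform bounds, on a uniform complex neighborhood of $\cS\times\Delta'$. Differentiation gives, on $\cS$,
\begin{align*}
\ell(h_i\xi)&=k_i(\ell\xi)+O(\sqrt{\eps_0}),\\
Dh_i(\xi)\nu&=k_i'(\ell\xi)\,\nu^X(s^i)\,\one+O(\sqrt{\eps_0}\|\nu\|),
\end{align*}
where $\nu^X$ is the first component of $\nu$ and the constants depend only on $d$.

Put $\cE=\{e\in E\mid \ell(e)=1,\ \|e-\one\|\le\theta_0\}$. For $e\in\cE$ and $\nu\in E'$ we obtain
\begin{equation}\label{eq:cone}
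Dh_i(\xi)e=D_i(\xi,e)\,\tilde e,\qquad Dh_i(\xi)\nu=O(\|\nu\|)\,\tilde e+\tilde\nu,\qquad\|\tilde\nu\|\le\|\nu\|/10,
\end{equation}
with $\tilde e\in\cE$ and $\tilde\nu\in E'$. The \emph{multiplier} $D_i$ is within two percent of $k_i'(\ell\xi)$, and $e\mapsto\tilde e$ is $\frac1{10}$-Lipschitz. For a word $w=w_1\cdots w_n$ put $h_w=h_{w_1}\circ\dots\circ h_{w_n}$, and let $D_w$ be the product of the multipliers. Then $\|Dh_w\|\le C|D_w|$, and a change of $e$ alters $D_w$ by a bounded factor. To \emph{apply} a word means to apply $h_w$.

Let $p_0,p_1,\dots$ be an orbit which follows the branches $\omega_0,\omega_1,\dots$. The preimages of the constant disks through $p_n$ converge to the \emph{stable disk} $\xi(p_0)\in\cS$. It depends continuously on the orbit, and $\xi(p_0)=h_{\omega_0}\xi(p_1)$. Distinct points of $C_W$ have distinct stable disks, and $\xi(G_Wp)=h_W\xi(p)$. A disk fixed by $h_W$ is contracted into itself by $f^{|W|}$, so the fixed points of $h_W$ correspond to those of $G_W$.

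Put $\xi^\pm=\xi(p^\pm)$. For $h_0$, the disk $\xi^+$ is a sink with a simple leading eigenvalue near $-1/2$ and eigenvector $e^+\in\cE$. The disk $\xi^-$ is a saddle with a single unstable eigenvalue, near $-2$. For any $\xi\in\cS$, some digit $j$ brings $\ell(\xi)$ within $0.01$ of $1/2$. Then
\begin{equation}\label{eq:sink}
h_0^mh_j\xi\to\xi^+\ \text{ uniformly, and the multipliers of $h_0$ lie in }[-0.6,-0.4].
\end{equation}

Call a curve in $\cS$ \emph{central} if its velocity is a non-zero multiple of an element of $\cE$. Call it \emph{crossing} if, moreover, $\ell$ runs through $[-0.01,0.01]$ along it.

\begin{lemma}\label{lem:cross}
If $\ell$ varies by at least $\eta$ along a central curve, then a word of digits, of length bounded in terms of $\eta$, maps a subcurve onto a crossing curve. Every crossing curve contains a point which converges to $\xi^-$ under $h_0$ at a uniform exponential rate.
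\end{lemma}

\begin{proof}
While the variation of $\ell$ is less than $0.05$, a suitable digit multiplies it by at least $1.5$. Once it is at least $0.05$, a suitable digit maps a subcurve onto a crossing curve. The map $h_0$ sends a subcurve of a crossing curve onto a crossing curve. So some point has all its iterates in $\{|\ell|\le0.01\}$. Its difference with $\xi^-$ never enters the expanded cone $\RR\cE$, and is therefore contracted.
\end{proof}

The words $\fm_l=\sL0^l\sR$, $l\ge1$, are called \emph{markers}. From now until the end of this section, words are concatenations of digits and markers. A \emph{twist} of $\fm_l$ is a small function $\tau_l(\mu)$. It replaces $h_{\fm_l}$ by $h_{\fm_l}+\tau_l(\mu)\one$; that is, it adds $(\tau_l,0,0)$ to the branch $\Psi_\sL$ in this marker. All the above applies to twisted branches.

Twists are realized by perturbations of the family. The points which follow $\fm_l$ inside $S^1\times[-1,1]\times Q$ form a compact subset of $M\times\Delta'$. These sets have pairwise disjoint neighborhoods, defined by the same itineraries in a larger box. Fix a function $\chi_l$ supported in the $l$-th neighborhood and equal to $1$ near the $l$-th set. For finitely many small twists, every orbit of the twisted branches is an orbit of
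\begin{equation}\label{eq:realize}
\tilde f_\mu(p)=f_\mu\Big(p-\sum_l\chi_l(p,\mu)\tau_l(\mu)\del_x\Big).
\end{equation}
For a fixed finite set of markers, $\|\tilde f-f\|_{C^r}=O(\max_l\|\tau_l\|_{C^r})$.

\subsection{Parablenders of every order}

Let $A\subset\ZZ_{\ge0}^k$ be a non-empty finite set which is \emph{initial}, that is, closed under decreasing the entries. A \emph{state} is $y=(\mu,e,(\xi_\beta)_{\beta\in A})$ with $\mu\in\Delta'$, $e\in\cE$, $\xi_0\in\cS$ and $\xi_\beta\in E$ for $\beta\neq0$. Its size is $|y|=\max_{\beta\ne0}\|\xi_\beta\|$. A word $w$ fixes $\mu$, acts on $e$ by (\ref{eq:cone}), and replaces $\sum\xi_\beta t^\beta$ by the $A$-part of the Taylor series of $h_{w,\mu+t}(\sum\xi_\beta t^\beta)$. This action and the multiplier are Lipschitz on sets of bounded size.

Let $y^+(\mu)$ be the state given by $e^+$ and the Taylor series of $\xi^+_{\mu+t}$. The action on the coefficients is triangular, with diagonal terms $Dh_w(\xi_0)$. So (\ref{eq:sink}) gives $h_0^mh_jy\to y^+(\mu)$, uniformly on sets of bounded size.

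\begin{prop}\label{prop:jets}
For every initial set $A$ there are finitely many markers, with arbitrarily small polynomial twists, and a constant $C$ with the following property. Given $C'$ and $\Gamma$, every state with $|y|\le C'$ admits a word $w$ in the digits and these markers, of length bounded in terms of $C'$ and $\Gamma$, such that
\[
|h_wy|\le C\qquad\text{and}\qquad|D_w(y)|\ge\Gamma .
\]
\end{prop}

\begin{proof}
For $A=\{0\}$ it suffices to note that some digit always has $|D_j|\ge1.5$. Suppose that the assertion holds for $A$, and let $A\cup\{\alpha\}$ be initial. Write the new coefficient as $\xi_\alpha=ce+\nu$ with $c\in\RR$ and $\nu\in E'$. A new state is then a triple $(y,\nu,c)$. Under a digit or a marker, $\xi_\alpha$ becomes $Dh(\xi_0)\xi_\alpha$ plus a function of $y$. By (\ref{eq:cone}), $\nu$ is transformed by an affine $\frac1{10}$-contraction depending on $y$, and
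\begin{equation}\label{eq:affine}
c\mapsto D(y)\,c+b(y,\nu).
\end{equation}
All coefficients are Lipschitz on bounded sets.

\smallskip
\emph{Step 1: itineraries and their values.}
Let $L$ be the length bound for $C'=C+1$ and $\Gamma=3$. A \emph{block} at $y$, where $|y|\le C+1$, is a word $w$ of length at most $L$, in the digits and the markers chosen so far, with $|h_wy|\le C+1$ and $|D_w(y)|\ge2$. The \emph{standard} block is the first such word, in a fixed ordering, with $|h_wy|\le C$ and $|D_w(y)|\ge3$. There is $C_1$ such that blocks preserve the condition $\|\nu\|\le C_1$, and sufficiently many blocks bring any $\nu$ into $\{\|\nu\|\le C_1-1\}$. Call a state \emph{tame} if $|y|\le C+1$ and $\|\nu\|\le C_1$.

An \emph{itinerary} consists of an initial word leading to a tame state, followed by an infinite sequence of blocks. Let $c_n$ be the value of $c$ after $n$ blocks, and let $D_n$ be the total multiplier up to that moment. Since $|D_{n+1}|\ge2|D_n|$, equation (\ref{eq:affine}) shows that the \emph{value} $q=\lim c_n/D_n$ exists and that
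\begin{equation}\label{eq:value}
|c_n-qD_n|\le B ,
\end{equation}
where $B$ does not depend on the state or on the initial word. For a fixed itinerary, $q-c$ does not depend on $c$.

For the states of a given bounded set we define a \emph{standard itinerary}. Its initial word is the first word provided by the induction hypothesis, followed by a fixed number of standard blocks which make $\|\nu\|\le C_1-1$. All its blocks are standard. It depends only on $y$, in a Borel way. There is $\vartheta>0$, depending only on the blocks, such that:
\begin{quote}
$(*)$ If a state has a standard itinerary of value $q$, then every $\eta$-close state has an itinerary with the same initial word and value $q+O(\eta^\vartheta)$.
\end{quote}
To see this, let $\Lambda_0\geq2$ be a Lipschitz constant for the blocks. Follow the same first $n$ blocks, where $\Lambda_0^n\asymp\eta^{-1/2}$, and continue with any blocks. The states stay $O(\eta^{1/2})$-close during these $n$ blocks, and the remaining ones contribute $O(2^{-n})$ to the value. Prefixing a marker to the itinerary changes only the implied constant in $(*)$.

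\smallskip
\emph{Step 2: non-zero values.}
Take $N>k/\vartheta$ unused markers. Give them twists $\sum_{\beta\in A\cup\{\alpha\}}\tau_{l,\beta}\mu^\beta$, whose coefficients are independent and uniformly distributed in an arbitrarily small interval. Take an $\eta$-net of $\Delta'$ with $O(\eta^{-k})$ points. At a point $\mu$ of the net, start from the state $(y^+,\nu^+,c^+)(\mu)$ of the sink. Apply the $l$-th new marker and then the standard itinerary. Let $q_l(\mu)$ be the value of the whole itinerary.

Use the Taylor coefficients of the twist at $\mu$ as coordinates; this change is unipotent. If the coefficients indexed by $A$ are fixed, so is the itinerary. The coefficient indexed by $\alpha$ adds a multiple of $\one\in\cE$ to $\xi_\alpha$. Hence $q_l(\mu)$ is an affine function of it, with slope bounded away from zero. For any constant $K$, the event $|q_l(\mu)|\le K\eta^\vartheta$ thus has probability $O(\eta^\vartheta)$. These events are independent for different $l$, because the standard itineraries do not use the new markers. The probability that all $N$ events occur at some point of the net is $O(\eta^{N\vartheta-k})$.

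We take $K$ large compared with the constant in $(*)$, and then $\eta$ small. We can now fix twists such that each point $\mu$ of the net admits $l$ with $|q_l(\mu)|>K\eta^\vartheta$.

\smallskip
\emph{Step 3: cancellation.}
Let $(y,\nu,c)$ be tame. Let $q_l$ be the non-zero value just found at a net point within $\eta$ of its parameter. Apply the digit in (\ref{eq:sink}) and then $0^m$. Denote the multiplier of this word by $D^{(m)}$. The new state is $(y_m,\nu_m,D^{(m)}c+c^0_m)$, where $(y_m,\nu_m,c_m^0)$ converges uniformly to the state of the sink. For $m\geq m_0$, this triple is $O(\eta)$-close to the state of the sink at the net point. By $(*)$ we can continue with the $l$-th marker and an itinerary so that the total value is
\[
q=c+q'/D^{(m)},\qquad|q'-q_l|\le|q_l|/2 .
\]
The ratios $D^{(m+1)}/D^{(m)}$ lie in $[-0.6,-0.4]$. So, if $|c|$ exceeds a constant $c_*$, we can choose $m\ge m_0$ with $D^{(m)}c/q_l\in[-14,-2]$. Then $|q|\le\frac{27}{28}|c|$.

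If $|c|\le c_*$, use blocks only, which gives $|q|\le c_*+B$. Put $c_0=2(c_*+B)$ and $\langle c\rangle=\max\{|c|,c_0\}$. In both cases we have an itinerary with
\[
|q|\le\tfrac{27}{28}\langle c\rangle .
\]
The length of its initial word is bounded in terms of $|c|$. The multiplier of that word is $O(1/\langle c\rangle)$.

\smallskip
\emph{Step 4: conclusion.}
Fix a large constant $c_1$, and stop this itinerary after the first block for which $\langle c\rangle|D_n|\ge c_1$. The new state is tame, and (\ref{eq:value}) gives
\[
\langle c_n\rangle\le0.99\,\langle c\rangle|D_n|=O(c_1).
\]
After $j\ge1$ repetitions of this procedure, the size of the state is bounded by a fixed constant. The total multiplier $D$ satisfies $c_0\le0.99^j\langle c\rangle|D|$, so it tends to infinity with $j$. The length of the word is bounded in terms of $j$ and $|c|$. Finally, any state of size at most $C'$ is made tame by a word of bounded length. This completes the induction.
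\end{proof}

\subsection{Persistent parabolic circles}

Fix $r$, and fix the twisted markers given by Proposition \ref{prop:jets} for $A=\{|\beta|\le r\}$. We use the maximum norm on $\CC^k$.

\begin{prop}\label{prop:parabolic}
Let $\fm$ be an unused marker, let $\delta>0$ be small, and let $\mu_0$ be within $\delta$ of $\Delta$. There are a word $W$ of even length and a real-analytic twist $\tau$ of $\fm$ such that:
\begin{enumerate}
\item $W$ contains $\fm$ once, and otherwise only digits and the markers fixed above.
\item $\tau$ is holomorphic on $\{|\mu-\mu_0|<2\delta\}$, where $|\tau|\le\delta^{r+1/3}$.
\item For real $\mu$ with $|\mu-\mu_0|\le\delta$, the map $G_W$ has exactly one fixed point, and this point depends analytically on $\mu$.
\end{enumerate}
\end{prop}

\begin{proof}
It suffices to prove this along a subsequence of any sequence of pairs $(\delta,\mu_0)$ with $\delta\to0$. Limits are taken along such a sequence. We assume that $\mu_0$ converges, and write $\mu=\mu_0+\delta t$.

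\smallskip
\emph{Step 1: a word which hardly depends on $t$.}
To $y^+(\mu_0)$ apply $\fm$ with zero twist, then a word given by Proposition \ref{prop:jets}, and then blocks. Let $P_n$ be the polynomial of the state after $n$ blocks, and let $D_n$ be the multiplier. Stop at the first $N$ with $|D_N|\ge\delta^{-r-1/2}$. Call the word $w$, and put $D=D_N$ and $T=\delta^{-1/(4r+4)}$. Define
\[
F(\zeta,\sigma,t)=h_{w,\mu}(\xi^+_\mu+\zeta/D),\qquad\text{where $\fm$ has twist }\sigma/D .
\]
We claim that $F$ is holomorphic and uniformly bounded on $\{\|\zeta\|,|\sigma|<\eta,\ |t|<T\}$, for some $\eta>0$ independent of $\delta$. Let $d_n$ be the difference between the iterate after $n$ blocks and $P_n(\delta t)$. The polynomials $P_n$ are uniformly bounded. So, with $L_n$ the derivative of the next block at $(P_n(0),\mu_0)$,
\[
d_{n+1}=L_nd_n+O\big(\delta T\|d_n\|+\|d_n\|^2+(\delta T)^{r+1}\big).
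\]
We have $\|L_{n-1}\cdots L_j\|\le C|D_n/D_j|$ and $|D_{n+1}|\ge2|D_n|$. Also $N\delta T\to0$ and $|D|(\delta T)^{r+1}\to0$. Variation of constants and induction give
\[
\|d_n\|\le C|D_n|\big((\delta T)^{r+1}+\eta/|D|\big)
\]
when $\eta$ is small. This proves the claim.

Since $T\to\infty$, Cauchy's estimate shows that the dependence of $F$ on $t$ tends to zero for $|t|<3$. For $\zeta=0$, $t=0$ and real $\sigma$, both $\del_\sigma F$ and $\del_\zeta F\cdot e^+$ are multiples of elements of $\cE$. The factors are bounded away from zero at $\sigma=0$, and hence for $|\sigma|<\eta$ after decreasing $\eta$.

Apply Lemma \ref{lem:cross} to the curve $F(0,\sigma,0)$, $|\sigma|\le\eta/2$, and extend $w$ by a bounded number of digits. We may then assume that $|w|$ is even and that, for some real $\sigma_0$, the disk $F(0,\sigma_0,0)$ lies on the stable manifold of $\xi^-$, in a prescribed small neighborhood of $\xi^-$. The above properties of $F$ hold on a neighborhood of $(\zeta,\sigma)=(0,\sigma_0)$ of fixed size.

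\smallskip
\emph{Step 2: passage near $\xi^\pm$.}
Put $h=h_0^2$. Let $\lambda\approx1/4$ and $\kappa\approx4$ be its leading eigenvalues at $\xi^+$ and $\xi^-$. All the objects in this step are holomorphic in $\mu$. Since $\lambda$ is simple and dominant,
\begin{equation}\label{eq:V}
\lambda^{-m}(h^m\xi-\xi^+)\to V(\xi)e^+
\end{equation}
locally uniformly on the complex basin of $\xi^+$. Parametrize the unstable curve of $\xi^-$ by $P$, with $hP(z)=P(\kappa z)$. This curve consists of the stable disks of the points of $C_0\setminus\{p^+\}$. If $s=s_0(x)$ on $C_0$, the equation $x=X(s_0(x))$ defines a $C^3$ function of $\xi=(X,Y)$. It recovers the point from its disk, and its derivative does not vanish on $\cE$. So, for real $\mu$ and up to constant factors, $z$ is the coordinate of Section \ref{ss:model} and $V(P(z))=v(z)$.

There is a holomorphic defining function $\phi$ of the local stable manifold of $\xi^-$ with
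\[
\phi\circ h=\kappa\phi\,(1+O(\phi)),\qquad\phi(P(z))=z+O(z^2).
\]
Indeed, if $\phi_0$ is any defining function and $\phi_0\circ h=g\phi_0$, multiply $\phi_0$ by $\prod_{j\ge0}(g\circ h^j\circ\varpi)/\kappa$, where $\varpi$ is a projection to that manifold, and normalize. For disks $\xi_j$ near $\xi^-$, for $m_j\to\infty$, and for $z$ near a compact part of $\RR$,
\begin{equation}\label{eq:pass}
\kappa^{m_j}\phi(\xi_j)\to z\quad\Longrightarrow\quad h^{m_j}\xi_j\to P(z).
\end{equation}
In fact, for fixed large $J$, the disks $h^{m_j-J}\xi_j$ approach the unstable curve, and $\phi$ takes the values $\kappa^{-J}(z+O(\kappa^{-J}))+o(1)$ on them. Apply $h^J$ and let $J\to\infty$.

\smallskip
\emph{Step 3: rescaling.}
Put $\Phi=\phi\circ F$. The form $D\phi(\xi^-)$ is a left eigenvector, and it is bounded away from zero on $\cE$. So the implicit function theorem gives a bounded holomorphic function $\sigma_1(t)$ on $\{|t|<3\}$ with $\Phi(0,\sigma_1(t),t)=0$. Along a subsequence, $\del_\sigma\Phi$ and $\del_\zeta\Phi\cdot e^+$ converge at these points to non-zero real constants $a_1$ and $a_2$.

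Choose $m,m'=O(\log(1/\delta))$ such that, at $\mu_0$, we have $D\lambda^m\to0$ and $\kappa^{m'}|D|\lambda^m\in[1,5]$. Since $\delta\log(1/\delta)\to0$, we may assume that $a_2\kappa^{m'}D\lambda^m$ converges to a constant $b\ne0$, uniformly for $|t|<3$. Put
\[
W=0^{2m'}w\,0^{2m},\qquad\tau=\big(\sigma_1(t)+\kappa^{-m'}\sigma/a_1\big)/D ,
\]
where $\sigma$ is now a new bounded parameter. By (\ref{eq:V}), we have $\kappa^{m'}\phi(h_wh^m\xi)\to\sigma+bV(\xi)$. By (\ref{eq:pass}),
\[
h_W(\xi)\to P(\sigma+bV(\xi)),
\]
uniformly for $|t|<3$, for $\xi$ in a complex neighborhood of any compact part of $P(\RR\setminus\{0\})$, and for $\sigma$ near any compact part of $\RR$. For real parameters, $C_W$ converges to $C_0$, and $G_W$ converges to $z\mapsto\sigma+bv(z)$ away from $p^\pm$. Since $G_W$ preserves the orientation, $b>0$.

\smallskip
\emph{Step 4: the fold.}
The fixed points of the limit map solve $\sigma=z-bv(z)$. By (\ref{eq:convex}), the right-hand side is negative for $z<0$. On $\{z>0\}$ it has a unique minimum $\sigma_*>0$, which is non-degenerate, at a point $z_*$. Write $\xi=P(z)+\nu$, with $\nu$ in a complement of $P'(z_*)$. For the limit map, the derivative of the fixed point equation with respect to $(\nu,\sigma)$ is invertible. Hence the solutions of $h_W\xi=\xi$ near $(P(z_*),\sigma_*)$ are parametrized by $z$, and $\sigma=\Sigma(z,t)$ on them, where the holomorphic function $\Sigma$ converges to $z-bv(z)$. Let $\sigma=\sigma(t)$ be the critical value of $\Sigma(\cdot,t)$ near $\sigma_*$. This defines $\tau$, and $\tau=O(\delta^{r+1/2})$.

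For real $t$, the map $G_W$ now has exactly one fixed point near $z_*$, and it is analytic in $t$. Other fixed points could accumulate only at $p^\pm$. But $G_W$ preserves the orientation. So (\ref{eq:convex}), applied to the endpoints, shows that it maps a small arc around $p^-$ to a small arc around $p^+$. It also maps a small arc around $p^+$ to a small arc around $z=\sigma_*$. Thus there is no other fixed point.
\end{proof}

\subsection{Proof for the smooth case}

A circle diffeomorphism is \emph{parabolic} if it has a unique fixed point, at which its derivative is $1$ and its second derivative is non-zero. We quote the following from \cite[Theorems 1.1 and 1.4]{Be}. The second assertion is a parametric form of the Herman--Yoccoz theorem \cite{He,Yo}.

\begin{thm}\label{thm:Berger}
Let $B'\Subset B\subset\RR^k$ be open sets. Any $C^\infty$ family $(g_\mu)_{\mu\in B}$ of parabolic circle diffeomorphisms has an arbitrarily $C^\infty$-small perturbation whose rotation number is a Diophantine constant on $B'$. Any $C^\infty$ family with constant Diophantine rotation number is conjugate to the rotation by a $C^\infty$ family of diffeomorphisms.
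\end{thm}

\begin{proof}[Proof of Proposition \ref{prop:dense}]
After applying Proposition \ref{prop:jets}, assign $2^k$ unused markers to the classes of $\ZZ^k$ modulo $2$. For each $\mu_0\in\delta\ZZ^k$ within $\delta$ of $\Delta$, apply Proposition \ref{prop:parabolic} with the marker of its class. Multiply the twist by $\psi((\mu-\mu_0)/\delta)$, where the fixed function $\psi$ equals $1$ on $\{|t|\le3/4\}$ and is supported in $\{|t|<1\}$. Twists of the same marker have disjoint supports, and we add them. By Cauchy's estimate, their $C^r$ norms are $O(\delta^{1/3})$. So (\ref{eq:realize}) is an arbitrarily $C^r$-small perturbation.

Over each cube $\{|\mu-\mu_0|\le3\delta/4\}$ we have a circle $C_W$ on which $G_W$ has a single fixed point $p(\mu)$. Its multiplier must be $1$, and it carries the only invariant probability measure. Hence the derivatives of the iterates grow subexponentially, also in the $\mu$-directions. The circles therefore form a $C^\infty$ family. Each word contains its own marker exactly once, so the $|W|$ iterates of $C_W$ are disjoint. Iterates belonging to different cubes are disjoint in $M\times\Delta'$. Thus $C^\infty$-small changes of the maps $G_W$, cut off near the boundaries of the cubes, can be realized simultaneously by $C^\infty$-small changes of the family which preserve the circles.

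We make three such changes, on slightly decreasing cubes which contain $\{|\mu-\mu_0|\le\delta/2\}$. First, for a suitable lift, $G_W(x)-x$ has constant sign. Adding a small multiple of $1-\cos2\pi(x-p(\mu))$ with that sign makes $G_W$ parabolic. Second, Theorem \ref{thm:Berger} makes $G_W$ smoothly conjugate to a fixed Diophantine rotation. Third, we replace this rotation by a nearby rotation of angle $p/q$, with $q\ge n_0$ and $p,q$ coprime, composed with a short flow of $\sin(2\pi qJx)\del_x$. Here $J=n\gamma_n$ and $n=q|W|$. This gives at least $n\gamma_n$ hyperbolic points of least period $n$ for each $\mu$ in the cube. The cubes cover $\Delta$.
\end{proof}

\section{Real analytic case}

\subsection{The $C^\omega$ topology}\label{ss:top}

Embed $M$ analytically in $\RR^N$. Let $M_\CC\subset\CC^N$ be a complexification, and let $\pi$ be a real holomorphic retraction of a neighborhood of $M$ in $\CC^N$ to $M_\CC$. For an open neighborhood $V$ of $M$ in $M_\CC$, let $\Diff^\omega_V(M)$ be the set of analytic diffeomorphisms which extend holomorphically to $V$, with the compact-open topology. A subset of $\Diff^\omega(M)$ is open if its intersection with each $\Diff_V^\omega(M)$ is open. Put $\cU_*=\cU\cap\Diff^\omega(M)$. This set is open, and it is non-empty because analytic diffeomorphisms are $C^4$-dense.

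We write $R_\theta(z)=z+\theta$ and $A(r)=\{z\in\CC/\ZZ\mid|\Img z|<r\}$. In this section no twists are used, and words are arbitrary. We say that $f\in\cU_*$ has an \emph{analytic Diophantine circle} if there are a word $w$ of even length, containing $\sR$ once and no $\sL$, and an analytic parametrization $\Gamma$ of $C_w$ such that $f^{|w|}\circ\Gamma=\Gamma\circ R_\theta$ with $\theta$ Diophantine. Theorem \ref{thm:analytic} follows by applying the next two propositions in turn.

\begin{prop}\label{prop:first}
Every $f\in\cU_*$ is a limit, in some $\Diff_V^\omega(M)$, of maps with an analytic Diophantine circle.
\end{prop}

\begin{prop}\label{prop:second}
Every $f\in\cU_*$ with an analytic Diophantine circle is a limit, in some $\Diff^\omega_V(M)$, of maps with the two properties in Theorem \ref{thm:analytic}.
\end{prop}

We use two classical results on a circle diffeomorphism $T$ with Diophantine rotation number $\theta$. If $T$ is $C^\infty$ (resp.\ analytic), it is $C^\infty$ (resp.\ analytically) conjugate to $R_\theta$ \cite{He,Yo}. If $r'<r$ and $T$ is holomorphic and close enough to $R_\theta$ on $A(r)$, then the conjugacy is holomorphic and close to the identity on $A(r')$ \cite{Ar61}.

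\subsection{An analytic Diophantine circle}

The following lemma is an instance of Moser's smoothing argument \cite{Mo}.

\begin{lemma}\label{lem:boot}
Let $f\in\cU_*$ and $F=f^{|w|}$. If a $C^\infty$ parametrization $\Gamma$ of $C_w$ satisfies $F\circ\Gamma=\Gamma\circ R_\theta$ with $\theta$ Diophantine, then $\Gamma$ is analytic.
\end{lemma}

\begin{proof}
We work in the coordinates $(x,u,s)$. Take an analytic vector field $Y$ with $Y\circ\Gamma$ close to $\Gamma'$, and put $F_\sigma=F+\sigma Y\circ F$. Let $\Gamma_1$ be holomorphic on a thin strip $A(r)$, with $\Gamma_1$ and $\Gamma_1'$ close to the values of $\Gamma$ and $\Gamma'$ at $\operatorname{Re}z$. For small $\sigma$ put $e=F_\sigma\circ\Gamma_1-\Gamma_1\circ R_\theta$.

We look for corrections $a\Gamma_1'+(0,b)$ of $\Gamma_1$ and $\varsigma$ of $\sigma$. We have $DF_\sigma(\Gamma_1)\Gamma_1'=\Gamma_1'\circ R_\theta+e'$. After discarding the quadratic term $ae'$, the linearized equation is triangular. Its normal part is an equation for $b\circ R_\theta-Nb$, where $N$ is a hyperbolic cocycle. It is solved on $A(r)$, with a uniform bound, by summing forward in $s$ and backward in $u$. Its tangential part is then an equation for $a\circ R_\theta-a$, in which $\varsigma$ has a coefficient close to $1$. It determines $\varsigma$, and $a$ with zero mean. On $A(r-\delta)$ the correction is $O(\delta^{-c}\|e\|)$ and the new error is $O(\delta^{-c}\|e\|^2)$, for a fixed $c$.

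Start from $\sigma=0$ and the Fourier truncation of $\Gamma$ of order $n$, on $A(1/n)$. For every $m$, this truncation agrees with a Taylor polynomial of $\Gamma$ in the imaginary direction up to $O(n^{-m})$. So its error is $O(n^{-m})$. For large $n$, Newton's method converges to an exact analytic solution $(\Gamma_*,\sigma)$. This solution tends to $(\Gamma,0)$ in $C^\infty(S^1)$ as $n\to\infty$.

Shift the parameter of $\Gamma$ so that the tangential component of $\Gamma_*-\Gamma$ has zero mean. Solve the same triangular system at $\Gamma$ on the real circle. With $\|\cdot\|_m=\|\Gamma_*-\Gamma\|_{C^m}+|\sigma|$, this gives $\|\cdot\|_0\le C\|\cdot\|_0\|\cdot\|_m$ for a fixed $m$. Hence $\Gamma_*=\Gamma$ for large $n$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:first}]
Put $f_\tau=f\circ\pi(\id+\tau Y)$, where the polynomial map $Y$ is $C^4$-close to $-\del_x$ on $H_\sR$ and to $0$ on the other $H_i$. Then $f_\tau\to f$ on a fixed complex neighborhood of $M$. Apply Section \ref{ss:disks} with the parameter $\tau$, restricted to an arbitrarily short interval around $0$. The derivative $\del_\tau h_\sR$ is close to $\one$, and the other $\del_\tau h_i$ are small. So $\tau\mapsto h_{\sR,\tau}(\xi^+_\tau)$ is a central curve of speed close to $1$.

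The proof of Lemma \ref{lem:cross} applies to this curve, since each expanding digit adds only a small vector to a growing velocity. We obtain a word $w'$ of even length, consisting of digits and one $\sR$, such that $h_{w',\tau}(\xi^+_\tau)$ is a crossing curve on some interval $[\tau_-,\tau_+]$.

Put $w=0^{2n}w'0^{2n}$ with $n$ large, and pass to the universal cover in $x$. Under the iterates of $h_0^2$, the two ends of the crossing curve converge to consecutive lifts of $\xi^+$. So for $\tau=\tau_\pm$, the map $h_w$ sends a neighborhood of $\xi^+$ into an integer translate of itself, and the two integers differ by one. Hence the rotation number of $G_w$ is not constant on $[\tau_-,\tau_+]$. It is continuous, so it is Diophantine for some $\tau$. Then $G_w$ is uniquely ergodic with zero Lyapunov exponent, and $C_w$ is $C^\infty$. The Herman--Yoccoz theorem and Lemma \ref{lem:boot} finish the proof.
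\end{proof}

\subsection{Homoclinic configurations}\label{ss:config}

Let $f$ have an analytic Diophantine circle, given by $w$, $\Gamma$ and $\theta$. Let $\hat C$ denote the union of its iterates, and also the complexification of this union. The local stable and unstable manifolds of $C_w$ are analytic, and so are the asymptotic phases on them. This follows from the contraction argument given after (\ref{eq:steps}) below, applied along the iterates of $\Gamma$.

Consider the circle of the sequence $\cdots ww\,\sL0\,ww\cdots$, with $\sL$ at time $0$. It is a transverse intersection of the stable and unstable manifolds, so it has an analytic parametrization $K_0$. The curves $K_j=f^j\circ K_0$ extend to a common strip. There are orientation-preserving analytic circle diffeomorphisms $S^\pm$ such that
\begin{equation}\label{eq:phase}
K_{2+j|w|}-\Gamma(S^++j\theta)\to0,\qquad K_{-j|w|}-\Gamma(S^--j\theta)\to0
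\end{equation}
exponentially on this strip as $j\to+\infty$. Choose $\beta\in\RR$ so that $(S^-)^{-1}(S^++\beta)$ has rotation number $\theta$. By the Herman--Yoccoz theorem, we can reparametrize $K_0$ so that
\begin{equation}\label{eq:beta}
S^+(z)+\beta=S^-(z+\theta).
\end{equation}

Next we construct complex neighborhoods of $M$ which cut $K_0$ but contain all the other curves with room to spare. The real curve $K_0$ lies in $H_\sL$, while $\hat C$ and the other real curves lie in the other $H_i$. Take a real polynomial $\psi$ with $|\psi-1|<1/10$ on $H_\sL$ and $|\psi|<1/10$ on the other $H_i$.

Near $K_0$ use the holomorphic coordinates $(z,b)\mapsto K_0(z)+(0,b)$. By a partition of unity, take a smooth conjugation-invariant function $\Phi\ge0$ near $M$ which vanishes exactly on $M$, has positive normal Hessian, and equals
\[
(\Img z)^2+|\Img b|^2\ \text{ near }K_0(S^1),\qquad c\,|\Img p|^2\ \text{ near the other }H_i .
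\]
It is strictly plurisubharmonic near $M$. So $V_0(r)=\{\Phi<r^2\}$ is Stein for small $r$ \cite{Ho}. Take $c$ small and then $r_0$ small. Then $\hat C$ is a closed curve in $V_0(2r_0)$, and $K_j(A(r_0))\subset V_0(r_0/3)$ for all $j\ne0$. Put $V_\infty=V_0(r_0/2)$. Fix an open set $Z\subset V_\infty$ which contains the closure of $\bigcup_{j\ne0}K_j(A(r_0))$ and on which $|\psi|<1/10$.

A \emph{configuration of width} $r\in(3r_0/4,r_0]$ consists of the following data, all compatible with complex conjugation.
\begin{enumerate}
\item Stein neighborhoods $V(r')\subset V_0(2r_0)$ of $M$, for $3r_0/4\le r'\le r$, each relatively compact in the later ones, with $V_\infty\Subset V(3r_0/4)$.
\item A map $f\in\cU_*$, holomorphic on $V(r)$, which equals the original map on $\hat C$.
\item Holomorphic curves $K_j$ on $A(r)$ with $f\circ K_j=K_{j+1}$, univalent maps $S^\pm$, and $\beta\in\RR$, which satisfy (\ref{eq:phase}) and (\ref{eq:beta}).
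\end{enumerate}
We require that $K_0$ is a proper embedding into $V(r)$, with $K_0^{-1}(V(r'))=A(r')$ and $|\psi\circ K_0-1|<1/10$. The other curves must lie in a compact subset of $Z$. Finally, all the curves must be graphs over $x$ of slope $O(\eps_0)$, along which the branches satisfy the first-order bounds of Section \ref{ss:model} with $3\eps_0$. For small $r_0$ we have just constructed a configuration of width $r_0$. The inequalities and inclusions above survive a small change of the data followed by a decrease of the width.

Fix a configuration. We need two tools.

\smallskip
\emph{Extension.} For $r_1<r_2\le r$ there is a bounded real linear operator
\[
\Ext:H^\infty(A(r_2))\to H^\infty(V(r_1)),\qquad\Ext(\sigma)\circ K_0=\sigma,\quad\Ext(\sigma)|_{\hat C}=0 .
\]
Indeed, $K_0$ and $\hat C$ are disjoint closed curves in the Stein manifold $V(r_2)$. Cartan's Theorem B \cite{Ho} and the open mapping theorem give extensions which are bounded by $C\|\sigma\|$ on an intermediate domain. The extension of least $L^2$ norm on that domain is linear in $\sigma$. We apply $\Ext$ coordinatewise to $\CC^N$-valued maps.

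\smallskip
\emph{Boundary value problems.} Over a smaller strip, use the coordinates $K_j(z)+(0,b)$ at time $j$, where $b=(b^u,b^s)$. Let $g$ be holomorphic on $Z$, equal to $f$ on $\hat C$, and $\eps$-close to $f$. By (\ref{eq:phase}), for some $\lambda<1$, the step of $g$ at time $j\ne0$ has the form
\begin{equation}\label{eq:steps}
(z,b)\mapsto\big(z+O(|b|),\ N_j(z)b+O(|b|^2)\big)+O\big(\eps(\lambda^{|j|}+|b|)\big).
\end{equation}
The constants do not depend on $j$, and Cauchy's formula gives the corresponding bounds on derivatives. The same form holds at $j=0$ for maps which are $\eps$-close to $f$ near $K_0$. The matrices $N_j$ are uniformly hyperbolic: $\tilde b=N_jb$ implies $|b^u|+|\tilde b^s|\le(|\tilde b^u|+|b^s|)/10$.

Prescribe $z$ at one time, $b^s$ at the initial time, and $b^u$ at the final time. Solve forward for $b^s$, backward for $b^u$, and by summation for $z$. All the terms in (\ref{eq:steps}) other than $z$ carry a factor $|b|$ or $\lambda^{|j|}$. So, for small data, this procedure is a contraction in the norm $\sup_j|z_j|+K\sum_j|b_j|$ with $K$ large, \emph{uniformly in the length of the time interval}. The solution is holomorphic in the data and Lipschitz in $g$, with uniform constants. On infinite intervals the same argument works with the weights $\lambda_1^{-|j|}$ in the sum, where $\lambda_1<1$ is close to $1$. Then $b_j$ tends to $0$ and $z_j$ converges, both exponentially.

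\begin{lemma}\label{lem:close}
Given a configuration of width $r$, a number $r'<r$ and an integer $n_0$, there is $g\in\cU_*$, equal to $f$ on $\hat C$ and arbitrarily close to $f$ on $V(r')$, such that $\#\Per_h(g,n)\ge n\gamma_n$ for some $n\ge n_0$.
\end{lemma}

\begin{proof}
Take $r'<r_1<r_2<r_3<r$ and a small $\eta>0$. By Runge's theorem in one variable, there is a real polynomial $\chi$ in $\psi$ with $|\chi|<\eta$ on $Z$ and $|\chi\circ K_0-1|<1/2$. For a small real pair $\sigma=(\sigma_0,\sigma_1)$ in $H^\infty(A(r_2),\CC^N)$, put
\[
\Xi_i=\pi\Big(\id+\chi\Ext\frac{\sigma_i}{\chi\circ K_0}\Big),\qquad g_\sigma=f\circ\Xi_0\circ\Xi_1^{-1}.
\]
Then $g_\sigma$ is holomorphic on $V(r')$, equals $f$ on $\hat C$, and tends to $f$ as $\sigma\to0$. Its restriction to $Z$ is Lipschitz in $\sigma$ with constant $O(\eta)$.

Take $m$ large with $m\theta$ close to $\beta$ modulo $1$, and put $l=2+m|w|$. Consider orbit segments $p_0,\dots,p_l$ which follow the word $\sL0w^m$, with
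\[
p_1=f(p_0),\qquad p_{j+1}=g_\sigma(p_j)\quad(1\le j<l).
\]
Use the coordinates of $K_j$ in the first half of the segment and those of $K_{j-l}$ in the second half. By (\ref{eq:phase}) and (\ref{eq:beta}), the change of coordinates in the middle is $(z,b)\mapsto(z+\theta,b)+o(1)$ as $m\to\infty$ and $m\theta\to\beta$. Prescribe $z\in A(r_3)$ and $b^s=0$ at time $0$, and $b^u=0$ at time $l$. The solution $p_j(z)$ is defined on all of $A(r_3)$, because $g_\sigma$ is evaluated only on $Z$.

Let $G$ be a real-analytic circle diffeomorphism which is close to $R_\theta$ on $A(r)$. Consider the map
\[
\sigma\mapsto\big(p_0-K_0,\ p_l\circ G^{-1}-K_0\big).
\]
On a ball which does not depend on $m$ or $G$, its Lipschitz constant is $O(\eta)$, hence less than $1/2$. Its value at $0$ tends to $0$ as $m\to\infty$, $m\theta\to\beta$ and $G\to R_\theta$. So it has a fixed point, which is as small as we wish. Put $g=g_\sigma$ and $\tilde K=p_l\circ G^{-1}$ for this fixed point. Then $\Xi_0\circ K_0=p_0$ and $\Xi_1\circ K_0=\tilde K$. Hence $g\circ\tilde K=p_1$, and
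\[
g^l\circ\tilde K=\tilde K\circ G .
\]
The circle $\tilde K(S^1)$ is normally hyperbolic, and its orbit meets $H_\sL$ once every $l$ steps. We take for $G$ a rational rotation of denominator $q\ge n_0$, composed with a short flow of $\sin(2\pi qJz)\del_z$, where $J=n\gamma_n$ and $n=ql$. This gives the required points.
\end{proof}

\begin{lemma}\label{lem:renew}
Given a configuration of width $r$ and $3r_0/4<r''<r'<r$, every $g\in\cU_*$ which equals $f$ on $\hat C$ and is close enough to $f$ on $V(r')$ belongs to a configuration of width $r''$.
\end{lemma}

\begin{proof}
Each of the following steps costs an arbitrarily small decrease of the width. Solve the boundary value problem for $g$ on $\ZZ$, with $z$ prescribed at time $0$. We obtain curves $\tilde K_j$ and phases $\tilde S^\pm$ which satisfy (\ref{eq:phase}) and are uniformly close to the old ones.

Choose $\tilde\beta$ so that $T=(\tilde S^-)^{-1}(\tilde S^++\tilde\beta)$ has rotation number $\theta$. We can take $\tilde\beta$ close to $\beta$, because the rotation number of a monotone family is strictly monotone at irrational values. Then $T$ is close to $R_\theta$. By Arnold's theorem, a reparametrization close to the identity restores (\ref{eq:beta}).

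Finally, $\Theta=\pi(\id+\Ext(\tilde K_0-K_0))$ is a real holomorphic embedding close to the identity, and $\Theta\circ K_0=\tilde K_0$. The Stein domains $\Theta(V(\cdot))$ complete the configuration.
\end{proof}

\subsection{Proof for the real-analytic case}

\begin{proof}[Proof of Proposition \ref{prop:second}]
Fix widths $r_0>r_1>\cdots$ whose limit exceeds $3r_0/4$, and put $f_0=f$. Suppose that $f_{j-1}$ belongs to a configuration of width $r_{j-1}$. Take $r'\in(r_j,r_{j-1})$. Lemma \ref{lem:close}, applied on a domain slightly larger than $V(r')$, gives an arbitrarily close map $g$ and $n_j\ge j$ with
\begin{equation}\label{eq:many}
\#\Per_h(g,n_j)\ge n_j\gamma_{n_j}.
\end{equation}

We perturb $g$ further, keeping (\ref{eq:many}), so that all periodic points of period at most $j$ become hyperbolic. For this we use maps $g\circ\pi(\id+Y)$, where $Y$ is holomorphic on $V(r_{j-1})$ and vanishes on $\hat C$. Such $Y$ have arbitrary $1$-jets at any finite subset of $M\setminus\hat C$, by Theorem B. Points of period at most $j$ stay away from $\hat C$, since $\theta$ is irrational. So the usual Kupka--Smale argument with finite-dimensional families of perturbations applies (see \cite{BT}). Call the resulting map $f_j$. By Lemma \ref{lem:renew}, it belongs to a configuration of width $r_j$, and the induction continues.

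Every $f_j$ is holomorphic on $V_\infty$, and $\sup_{V_\infty}|f_j-f_{j-1}|$ can be made as small as we wish. The two properties obtained at the $j$-th step are $C^1$-open. We choose all later increments so small that these properties hold for the limit. Then $f_j$ converges uniformly on $V_\infty$ to an analytic diffeomorphism $f_\infty$, which is as close to $f$ as we wish. All its periodic points are hyperbolic, and $\#\Per_h(f_\infty,n_j)\ge n_j\gamma_{n_j}$ for every $j$.
\end{proof}

\end{document}
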